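\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{problem}{Problem}
\newcommand{\In}{\mathit{In}}
\newcommand{\Ex}{\mathit{Ex}}
\newcommand{\T}{\mathcal T}
\SetKwProg{Fn}{Function}{}{}
\DontPrintSemicolon

\title{Enumerating Overlapping Patterns with Delay Independent of Input Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphlets can be listed at a cost per solution that depends only on their order, and not on the host graph. Such guarantees usually rely on reaching each solution in exactly one way. We study solutions with many witnesses, such as a label pattern that occurs many times in a graph, or an assignment that satisfies many terms of a DNF formula. Capelli and Strozecki conjectured that, already for DNF formulas, no delay polynomial in the size of a solution is possible after polynomial preprocessing.

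We disprove this conjecture, with two results. First, the words of length $k$ of any context-free grammar or nondeterministic automaton over an alphabet $\Sigma$ can be listed without repetition with delay $(k\log|\Sigma|)^{O(1)}$. In particular, the distinct walk and tree patterns of a labelled graph can be listed with delay independent of the graph size. Second, the models of any DNF formula can be listed with optimal delay: a model with $k$ true variables takes $O(k+1)$ time. Both algorithms are deterministic and use polynomial preprocessing time and polynomial space.
\end{abstract}

\section{Introduction}

Small patterns are used to index and compare large networks, so one would like the cost of finding a pattern to depend on the pattern alone. Conte et al.~\cite{graphlets} achieved this for connected subgraphs. Allowing an additive term polynomial in the input, they list those with $k$ vertices in $O(k^2)$ time each, and those with $k$ edges in $O(k)$ time each. The worst-case form of this guarantee is known as \emph{strong polynomial delay}~\cite{survey}: after polynomial preprocessing, the time spent before each solution is polynomial in the size of that solution. The general question is which enumeration problems admit it.

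A graphlet is its own witness, and a recursive algorithm can arrange to reach it just once. Many other patterns have a large number of witnesses. For example, one label sequence may be spelled by exponentially many walks of a graph. Listing the witnesses and discarding repetitions is then too slow. Recursing on the solutions avoids repetitions, but each call must carry all surviving witnesses, and its cost grows with the input. We consider two basic problems of this kind.

\begin{problem}[$k$-Word Enumeration]\label{p:words}
Given a context-free grammar $\Gamma$ over an alphabet $\Sigma$ with $|\Sigma|\ge2$, and an integer $k\ge1$, list every word of length $k$ generated by $\Gamma$ exactly once.
\end{problem}

\begin{problem}[DNF Model Enumeration]\label{p:dnf}
Given a set $V$ of $n$ elements and $m$ pairs $(\In_i,\Ex_i)$ of disjoint subsets of $V$, list exactly once every $S\subseteq V$ such that $\In_i\subseteq S$ and $S\cap\Ex_i=\emptyset$ for some $i$.
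\end{problem}

The grammar may be ambiguous. Problem~\ref{p:words} therefore covers nondeterministic automata, label patterns of graphs (Section~\ref{s:patterns}), and Problem~\ref{p:dnf} with solutions written as bit vectors. Problem~\ref{p:dnf} is arguably the simplest setting in which witnesses overlap, and its input can be exponentially larger than a solution. The \emph{DNF Enumeration Conjecture} of Capelli and Strozecki~\cite{dnf} asserts that it has no algorithm with strong polynomial delay.

Our main result is that both problems have such algorithms. We solve Problem~\ref{p:words} with delay $(k\log|\Sigma|)^{O(1)}$, whatever the size of $\Gamma$ (Theorem~\ref{t:words}). We solve Problem~\ref{p:dnf} with delay $O(|S|+1)$ before each solution $S$, which is the time needed to write it (Theorem~\ref{t:dnf}). Either result refutes the conjecture. The algorithms are deterministic, and their preprocessing time and space are polynomial even when there are exponentially many solutions. These polynomials have large degree, so the results concern what is possible in principle.

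Technically, both algorithms remove repetitions from polynomially many solutions at a time. For grammars, we cover the words by products of large sets, and compute unions of these products by rectangular matrix multiplication. For DNF formulas, we need no algebra. We weight the terms and branch on a variable whenever a tenth of the weight fixes it. A potential argument shows that this creates few recursive calls. When no such variable exists, a constant fraction of the weight lies on terms whose models can be generated in constant amortized time, and we remove those terms.

\subsection{Related Work}

Standard backtracking solves Problem~\ref{p:dnf} with $O(mn)$ delay. Capelli and Strozecki~\cite{dnf} obtained constant delay for terms of bounded width, and $O(n^2)$ delay with exponential space for monotone formulas. For general formulas they obtained average delay $n^{O(1)}m^{1-\log_32}$. We know of no better published bound for general formulas. Lemma~\ref{l:tame} uses their idea of merging equal restricted terms and charging the remaining terms to models.

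For nondeterministic automata, the algorithms of~\cite{ackerman,arenas,spanners} have delay polynomial in the size of the automaton. Delay linear in the solution is known for unambiguous automata and grammars~\cite{arenas,annotated}. This does not help in general, since removing ambiguity can cause an exponential blow-up.

The work closest to Section~\ref{s:words} is that of Bringmann, Fischer and Wang~\cite{projected}. They study the listing of tree patterns with projected nodes and the relation between listing and enumeration, and they also draw on Coppersmith's algorithm~\cite{coppersmith}. The words of a fixed length accepted by an automaton form such a pattern. We claim no priority for constant $k$ or for the use of that tool. What matters here is the polynomial dependence on $k$, which is part of the input. Lemma~\ref{l:unions} adapts the successive refinement of supports used in output-sensitive matrix multiplication~\cite{sparse}. Cutting a derivation into an inner and an outer part, as in Lemma~\ref{l:cover}, is standard in knowledge compilation~\cite{bova}.

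\section{Preliminaries}

\subsection{Notation}

We write $[n]=\{1,\dots,n\}$, and logarithms are in base two. We work on a word RAM whose words have logarithmic length in the input size, with $k$ given in unary. The \emph{size} $\|S\|$ of a solution is its length if it is a binary word, and $|S|+1$ if it is a set.

A \emph{term} on a set $X$ is a pair $T=(\In,\Ex)$ of disjoint subsets of $X$. It \emph{fixes} the elements of $\In$ to $1$ and those of $\Ex$ to $0$. Its \emph{width} is $|\In\cup\Ex|$, and its \emph{dimension} $\dim T$ is $|X|$ minus its width. Its \emph{models} are the $2^{\dim T}$ sets $S\subseteq X$ that contain $\In$ and avoid $\Ex$. A model of a list $\T$ of terms is a model of at least one of them. Lists may contain repeated terms.

For $x\in X$ and $b\in\{0,1\}$, the list $\T[x=b]$ on $X-x$ is obtained by dropping the terms that fix $x$ to $1-b$ and deleting $x$ from the others.

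\subsection{Basic techniques for efficient enumeration}

\emph{Binary partition} splits the solutions according to the value of one bit and recurses on the nonempty parts. Suppose that we can test in time $\tau$ whether a partial assignment of $n$ bits extends to a solution. Then binary partition lists the solutions with delay $O(n\tau)$.

Section~\ref{s:words} also uses two published results. Let $p$ be a prime.
\begin{description}
\item[(A)] If $M\le H^{0.1}$, $p>H$ and $\log p=O(\log H)$, then an $H\times M$ matrix and an $M\times H$ matrix over $\mathbb F_p$ can be multiplied in $H^2(\log H)^{O(1)}$ time~\cite{coppersmith}. See~\cite{williams} for an exposition.
\item[(B)] Given distinct nonzero $a_1,\dots,a_s\in\mathbb F_p$ and the values $\sum_i v_ia_i^t$ for $0\le t<s$, one can recover $v_1,\dots,v_s$ with $s(\log 2s)^{O(1)}$ field operations~\cite{kaltofen}.
\end{description}

\subsection{Obtaining Delay Bounds}

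The following form of Uno's output queue~\cite{queue} reduces both theorems to amortized bounds.

\begin{lemma}\label{l:queue}
Suppose that an algorithm traverses a binary tree of depth at most $n$ depth-first, uses space $Z$, and writes solutions of size between $1$ and $n+1$. Let $a,B\ge1$. Assume that the work at any single node takes at most $B$ steps, and that every complete subtree takes at most $a\sigma+B$ steps, where $\sigma$ is the total size of its solutions. Then, after $O(n(a+B))$ preprocessing time, the solutions can be output with delay $O(a\|S\|)$ before each $S$, in space $O(Z+nB)$.
\end{lemma}
\begin{proof}
Any time interval of the traversal consists of work at the nodes of two root paths and of complete subtrees hanging from those paths. If solutions of total size $\sigma$ are written during the interval, its length is thus at most $a\sigma+B'$, where $B'=4(n+1)B$.

Write the solutions into a queue, and call the queue full when their total size is at least $B'/a+1$. The preprocessing runs the traversal until the queue is full or the traversal ends. Each subsequent round removes the first solution $S$ from the queue. It then runs the traversal for $a\|S\|$ steps, stopping early if the queue becomes full or the traversal ends, and finally outputs $S$.

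Consider the end of a round at which the traversal has not ended. Suppose that the rounds since the queue was last full removed total size $\sigma$. These rounds ran $a\sigma$ steps, so they inserted total size at least $\sigma-B'/a$. Hence the queue is nonempty. Its total size never exceeds $B'/a+n+2$.
\end{proof}

\section{Enumeration of $k$-words}\label{s:words}

Replace each letter by a binary code of length $\lceil\log|\Sigma|\rceil$, and put $n=k\lceil\log|\Sigma|\rceil$. Convert the grammar to Chomsky normal form, and make a copy of each nonterminal for each interval of $[n]$. We call these copies \emph{gates}, and write $I_g$ for the interval of a gate $g$. If $|I_g|=1$, the rules of $g$ have the form $g\to0$ or $g\to1$. Otherwise they have the form $g\to g'g''$, where $I_{g'}$ and $I_{g''}$ split $I_g$. The \emph{root} is the copy of the start symbol with interval $[n]$.

Let $M\ge\max\{n,2\}$ bound the number of gates and rules. It is polynomial in $|\Gamma|$ and $k$. If $M\ge2^n$, the preprocessing can test all binary words of length $n$, so we assume $\log M\le n$. We set $H=M^{10}$.

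Let $A_g\subseteq\{0,1\}^{I_g}$ be the set of words derived from $g$. Let $B_g\subseteq\{0,1\}^{[n]\setminus I_g}$ be the set of \emph{contexts} of $g$, that is, the words produced outside $I_g$ by a derivation from the root that leaves $g$ unexpanded. Combining a word of $A_g$ with a context in $B_g$ always gives a solution. We identify such a pair with that solution.

\begin{observation}\label{o:test}
Any set $A_g$ can be listed with delay $O(nM)$. Given a set $\mathcal G$ of gates with the same interval, the contexts $z\in\bigcup_{g\in\mathcal G}B_g$ can be listed with delay $O(nM)$, each together with $S_z=\{g\in\mathcal G: z\in B_g\}$.
\end{observation}
\begin{proof}
Given a partial assignment, a bottom-up pass finds the gates that derive a word consistent with it. A top-down pass then marks the root, and marks a child in a rule whenever the parent is marked and the sibling was found in the first pass. For an assignment outside $I_g$, the gate $g$ is marked exactly when $B_g$ has a consistent context. Both passes take $O(M)$ time, so binary partition applies.
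\end{proof}

\subsection{Computing many unions at once}

A union of up to $M$ sets may be $M$ times smaller than the sum of their sizes. We can avoid this factor when the sets are large and many unions are requested together.

\begin{lemma}\label{l:unions}
Let $W$ be a power of two with $H\le W\le M^{O(1)}$. Suppose that we are given at most $M$ sets $F_g\subseteq[W]$, each with at least $H$ elements. After $M^{O(1)}$ preprocessing time, for any batch of nonempty index sets $S_1,\dots,S_q$, the unions $U_j=\bigcup_{g\in S_j}F_g$ can be computed in time
\[
\Bigl(HW+\sum_{j}|U_j|\Bigr)(\log M)^{O(1)}.
\]
\end{lemma}
\begin{proof}
Find a prime $p$ with $MW<p\le2MW$. For each \emph{level} $\ell=0,\dots,\log W$, split $[W]$ into $2^\ell$ equal intervals, called \emph{cells} and numbered from $1$. Let $c^\ell_g(i)$ be the number of elements of $F_g$ in cell $i$. The preprocessing computes
\[
\mu^\ell_g(t)=\sum_i c^\ell_g(i)\,i^t \bmod p\qquad(0\le t<2W).
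\]

Put $v^\ell_j(i)=\sum_{g\in S_j}c^\ell_g(i)$. This integer is less than $p$, and it is positive exactly when cell $i$ meets $U_j$. We find these cells level by level. At level $0$ the only cell meets every $U_j$, and at the last level the cells that meet $U_j$ are its elements.

Suppose that level $\ell-1$ is done. Let $J_j$ consist of the two halves of each cell of that level that meets $U_j$. Then $J_j$ contains the support of $v^\ell_j$, and $|J_j|\le2|U_j|$. Let $s_j$ be the least number of the form $2^rH$, with $r\ge0$, that is at least $|J_j|$. We have $s_j\le2W$, and $s_j\le4|U_j|$ because $|U_j|\ge H$. Moreover,
\[
\sum_{i\in J_j}v^\ell_j(i)\,i^t\equiv\sum_{g\in S_j}\mu^\ell_g(t)\pmod p .
\]

Consider the $q_s$ indices $j$ with $s_j=s$. Their right-hand sides for all $t<s$ form the product of a $q_s\times M$ incidence matrix and an $M\times s$ matrix. This splits into $\lceil q_s/H\rceil\cdot s/H$ products of the kind in (A), and takes $(q_s+H)s(\log M)^{O(1)}$ time. By (B), the first $|J_j|$ values for $j$ determine $v^\ell_j$ modulo $p$, and hence exactly, in $|J_j|(\log M)^{O(1)}$ time.

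There are $O(\log M)$ levels and $O(\log M)$ values of $s$. Summing over them proves the bound.
\end{proof}

\subsection{Covering the words by products}

Call a gate \emph{big} if $|A_g|\ge H$, and \emph{small} otherwise. By listing up to $H$ words per gate, we can classify all gates in polynomial time, and obtain $A_g$ explicitly for the small ones.

\begin{lemma}\label{l:cover}
Suppose that the root is big. In $M^{O(1)}$ time we can compute, for every big gate $g$, a set $F_g\subseteq A_g$ with $H\le|F_g|\le2MH^2$, such that the set of solutions is $\bigcup_{g\text{ big}}F_g\times B_g$.
\end{lemma}
\begin{proof}
Let $F_g$ consist of $H$ arbitrary words of $A_g$, together with all concatenations in $A_{g'}A_{g''}$ for the rules $g\to g'g''$ whose two children are small. The size bounds hold, and each $F_g\times B_g$ consists of solutions.

Conversely, take a derivation of a solution. Starting at the root, move to a big child for as long as there is one. Gates of length one are small, so we stop at a big gate $g$ whose rule has two small children. The solution then lies in $F_g\times B_g$.
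\end{proof}

Let $W$ be the least power of two that is at least $2M^2H^2$. For each interval $I$, we number the words in the sets $F_g$ with $I_g=I$ by elements of $[W]$, so that Lemma~\ref{l:unions} applies to these sets. Algorithm~\ref{a:list} uses this to list the solutions with a given prefix, up to a cap $\Theta\ge H$.

\begin{algorithm}[ht]
\caption{Listing the solutions with prefix $u$, unless there are more than $\Theta$.}\label{a:list}
\Fn{\textnormal{\textsc{List}}$(u,\Theta)$}{
 Delete the terminal rules that contradict $u$, and classify the gates\;
 \lIf{the root is small}{\Return its words}
 Compute the sets $F_g$, and create an empty trie $Q$\;
 \ForEach{interval $I$ of a big gate}{
  Preprocess the sets $F_g$ with $I_g=I$ by Lemma~\ref{l:unions}\;
  \ForEach{batch of $W$ contexts of the big gates on $I$ (the last may be shorter)}{
   Compute $U_z=\bigcup_{g\in S_z}F_g$ for every context $z$ in the batch\;
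   Insert all words of $U_z\times\{z\}$ into $Q$, for every such $z$\;
   \lIf{$|Q|>\Theta$}{\Return ``too many''}
  }
 }
 \Return $Q$\;
}
\end{algorithm}

\begin{lemma}\label{l:list}
Algorithm~\ref{a:list} returns all solutions with prefix $u$ if there are at most $\Theta$, and ``too many'' otherwise. It runs in time $R+c\,\Theta$, where $R=M^{O(1)}$ and $c=n^{O(1)}$ do not depend on $u$ or $\Theta$.
\end{lemma}
\begin{proof}
Correctness follows from Lemma~\ref{l:cover}, applied after the deletion of rules. The preprocessing steps take $M^{O(1)}$ time. So does the last batch processed for each interval, since a batch produces at most $W^2$ words.

Every other batch has $W$ contexts, so $\sum_z|U_z|\ge HW$. By Observation~\ref{o:test}, Lemma~\ref{l:unions} and $\log M\le n$, such a batch takes $n^{O(1)}$ time per word produced. For a fixed interval, all words produced are distinct. Those produced before the last batch belong to $Q$ at a time when $|Q|\le\Theta$, so there are at most $\Theta$ of them. Finally, there are at most $n^2$ intervals.
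\end{proof}

\subsection{Generating all $k$-words using Algorithm~\ref{a:list}}

\begin{theorem}\label{t:words}
Problem~\ref{p:words} can be solved deterministically with delay $(k\log|\Sigma|)^{O(1)}$, using preprocessing time and space polynomial in $|\Gamma|$ and $k$.
\end{theorem}
\begin{proof}
We may assume $R\ge H$. Starting with the empty prefix, call $\textsc{List}(u,R)$. If it returns a set of words, write them. Otherwise recurse on $u0$ and $u1$. The recursion tree has depth at most $n$, and its leaves partition the solutions. Each node takes $O(cR)$ time and space.

Every internal node has more than $R$ solutions, and nodes of the same depth have disjoint sets of solutions. A subtree with $N$ solutions therefore has at most $nN/R$ internal nodes, and at most $2nN/R+1$ nodes in all. It takes $O(cnN+cR)$ time, and its solutions have total size $nN$. Lemma~\ref{l:queue}, with $a=O(c)$ and $B=O(cR)$, gives delay $n^{O(1)}$ with polynomial preprocessing time and space.
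\end{proof}

\subsection{Walk and tree patterns in graphs}\label{s:patterns}

Let $G$ be a graph with vertex labels $\lambda(v)\in\Sigma$. A \emph{walk pattern} is the label sequence of a walk. A \emph{tree pattern} is a labelled, ordered, rooted tree that has a label-preserving homomorphism into $G$. Its \emph{order} is the number of vertices, counted with repetition for a walk.

\begin{corollary}
The distinct walk patterns or tree patterns of order $k$ in $G$ can be listed with delay $(k\log|\Sigma|)^{O(1)}$, using preprocessing time and space polynomial in $|G|$ and $k$.
\end{corollary}
\begin{proof}
For walks, use the rules $P_v\to\lambda(v)$ and $P_v\to\lambda(v)P_u$ for each neighbor $u$ of $v$. For trees, add two bracket letters and use the rules $P_v\to[\,\lambda(v)\,C_v\,]$, $C_v\to\varepsilon$ and $C_v\to P_uC_v$. In both cases the start symbol derives every $P_v$. The patterns correspond bijectively to the words of length $k$ and $3k$, respectively.
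\end{proof}

More generally, on a given input, the configurations of a nondeterministic logspace transducer form an automaton of polynomial size. Applying Theorem~\ref{t:words} to each output length in increasing order shows that every problem in the class $\mathrm{RelationNL}$ of Arenas et al.~\cite{arenas} has strong polynomial delay.

\section{Enumeration of DNF models}\label{s:dnf}

We now reduce the delay for Problem~\ref{p:dnf} to the size of the solution. After removing repeated terms we have $m\le3^n$, and we may assume $m,n\ge2$. Put
\[
L=\lceil\log(mn)\rceil,\qquad D=52L.
\]
Then $L=O(n)$, and $2^D$ is polynomial in $mn$. Sections~\ref{s:tame}--\ref{s:time} handle lists whose terms all have dimension at most $D$. Section~\ref{s:all} removes this restriction.

\subsection{Tame terms}\label{s:tame}

Fix an order of $X$. A term is \emph{tame} if, for every $z\le|X|$, it fixes at most $z/8$ of the last $z$ elements.

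\begin{lemma}\label{l:tame}
If a list of at most $m$ tame terms on $X$ has $N$ models, then binary partition can visit each model once in $O(m(|X|+1)+N)$ total time.
\end{lemma}
\begin{proof}
Branch on the elements in the given order, and abandon empty lists. Store each term as a string over the unassigned elements, and remove repeated terms by radix sorting at the root and after each restriction.

Consider a node with $z$ unassigned elements. Each of its terms has width at most $z/8$, so the number of distinct terms is at most
\[
\sum_{i\le z/8}\binom zi2^i\le16^{z/8}\sum_{i=0}^z\binom zi\Bigl(\frac2{16}\Bigr)^i=\Bigl(\frac{9\sqrt2}8\Bigr)^z\le\Bigl(\frac85\Bigr)^z.
\]
The node thus computes its children in $O((z+1)(8/5)^z)$ time. On the other hand, any one of its terms gives it at least $2^{7z/8}\ge(9/5)^z$ models. Nodes with the same $z$ have disjoint sets of models. Apart from the initial sorting, the total time is therefore $O\bigl(N\sum_{z\ge0}(z+1)(8/9)^z\bigr)=O(N)$.
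\end{proof}

\subsection{Partition strategy}

Give a term $T$ the \emph{weight} $(11/8)^{\dim T}$, and let $\Omega(\T)$ be the total weight of a list $\T$. An element is \emph{heavy} if the terms that fix it have total weight at least $\Omega(\T)/10$. The next lemma finds tame terms when there is no heavy element. Its proof is a discrete version of the rising sun lemma.

\begin{lemma}\label{l:shift}
Suppose that a nonempty list $\T$ on $X$ has no heavy element, and that its terms have dimension at most $D$. Then $|X|\le2D$. Moreover, for some cyclic shift of any given order of $X$, the tame terms have total weight at least $\Omega(\T)/5$.
\end{lemma}
\begin{proof}
If $X$ is empty, every term is tame. Let $r=|X|>0$. Summing over the elements shows that the weighted average width of the terms is less than $r/10$. Some term therefore has dimension greater than $9r/10$, and $r\le2D$ follows.

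Arrange $X$ on a circle, and fix a term of width $w$. Call a position \emph{bad} if it ends an interval of length at most $r$ in which more than an eighth of the elements are fixed. The term is tame for a shift exactly when the last position of that shift is not bad.

We claim that the number $\beta$ of bad positions is at most $8w$. Unroll the circle periodically onto the integers, and consider the positions $1,\dots,tr$. Select the rightmost bad position and an interval that witnesses it. Then select the rightmost bad position to the left of that interval, and continue in this way. The selected intervals are disjoint, cover all $t\beta$ bad positions, and lie within $t+1$ periods. Hence $t\beta\le8(t+1)w$, and letting $t$ grow proves the claim.

For a uniformly random shift, the term thus fails to be tame with probability at most $8w/r$. The expected weight of the terms that are not tame is at most $\frac8r\cdot\frac r{10}\,\Omega(\T)=\frac45\Omega(\T)$.
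\end{proof}

Algorithm~\ref{a:peel} combines the two cases. Its \emph{nodes} are the calls with a nonempty list, and each is either a \emph{branching} node or a \emph{peeling} node. The elements currently assigned the value $1$ are kept on a stack, so a solution $S$ can be written in $O(|S|+1)$ time.

\begin{algorithm}[ht]
\caption{Listing the models of terms of dimension at most $D$.}\label{a:peel}
\Fn{\textnormal{\textsc{Peel}}$(X,\T)$}{
 \lIf{$\T$ is empty}{\Return}
 \eIf{some $x\in X$ is heavy}{
  \textsc{Peel}$(X-x,\T[x=0])$\;
  \textsc{Peel}$(X-x,\T[x=1])$\;
 }{
  Choose a cyclic shift by Lemma~\ref{l:shift}, and let $\T'$ be the tame terms\;
  Visit the models of $\T'$ by Lemma~\ref{l:tame}, and write those not seen before\;\label{line:seen}
  \textsc{Peel}$(X,\T\setminus\T')$\;
 }
}
\end{algorithm}

Each assignment determines one downward path in the recursion tree. The path follows the assigned value at a branching node, and the only child at a peeling node. A term satisfied by the assignment stays on this path until it is peeled. Every model is therefore visited at least once, and at most once for each peeling node on its path.

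It remains to implement the test on line~\ref{line:seen}. Let $u$ be a peeling node with no peeling ancestor, and let $X_u$ be its set of unassigned elements. A model visited in the subtree of $u$ is visited nowhere else, and it is determined by its values on $X_u$. Since $|X_u|\le2D$, these values fit in $O(1)$ machine words, which we update whenever an element is assigned. We use them as an address in a bit table of size $2^{2D}$. The table is initialized once, during preprocessing. On leaving $u$ we clear the entries that were set. Each test then takes constant time, and each model is written exactly once.

\subsection{Time complexity analysis}\label{s:time}

As in push-out amortization~\cite{pushout}, we compare a node with the sum over its children. Here the comparison bounds the size of the tree.

\begin{lemma}\label{l:potential}
Suppose that Algorithm~\ref{a:peel} starts with at most $m$ terms of dimension at most $D$. Then its recursion tree has at most $m^2(121/64)^D$ leaves, and every downward path contains $O(L)$ peeling nodes.
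\end{lemma}
\begin{proof}
Consider a branching node of weight $\Omega$. Let $p_0$, $p_1$ and $f$ be the fractions of its weight on the terms that fix $x$ to $0$, fix it to $1$, and leave it free. Since $x$ is heavy, $f\le9/10$. A surviving term keeps its dimension if it fixes $x$, and loses one dimension otherwise. The two new lists therefore have weights $\Omega_b=(p_b+\frac8{11}f)\Omega$ for $b\in\{0,1\}$. Using $p_0+p_1=1-f$ and convexity, we get
\[
\frac{\Omega_0^2+\Omega_1^2}{\Omega^2}\le\Bigl(1-\frac{3f}{11}\Bigr)^2+\Bigl(\frac{8f}{11}\Bigr)^2=1-\frac{f(66-73f)}{121}\le1,
\]
because $9/10<66/73$. At a peeling node, the child has weight at most $\frac45\Omega$.

Thus the squared weight of a node is at least the sum of the squared weights of its children. Every node has weight at least $1$, and the root has weight at most $m(11/8)^D$. This bounds the number of leaves. Along a path the weight never increases, and each peeling multiplies it by at most $4/5$. Hence a path has $O(\log m+D)=O(L)$ peeling nodes.
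\end{proof}

\begin{lemma}\label{l:block}
Under the same assumptions, Algorithm~\ref{a:peel} runs in time $O(2^D/n+LN+\sigma)$, where $N$ is the number of solutions written and $\sigma$ is their total size.
\end{lemma}
\begin{proof}
After multiplication by $8^D$, the weights are integers of $O(L)$ bits. A node finds a heavy element and restricts its list in $O(mn)$ time. A peeling node tries all cyclic shifts and sorts its tame terms in $O(mL^2)$ time. Both bounds are $O(mn^2)$.

The depth of the tree is $O(n+L)=O(n)$. By Lemma~\ref{l:potential}, these operations take $O(m^3n^3(121/64)^D)$ time in total. Since $(128/121)^{13}>2$, we have $(128/121)^D\ge2^{4L}\ge(mn)^4$, so this total is $O(2^D/n)$.

Each model is visited $O(L)$ times, at constant amortized cost by Lemma~\ref{l:tame}. Writing the solutions takes $O(\sigma)$ time.
\end{proof}

\subsection{Generating all models using Algorithm~\ref{a:peel}}\label{s:all}

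To absorb the term $LN$, we show that one term of large dimension forces most models to be large.

\begin{lemma}\label{l:large}
If a list of at most $m$ terms contains a term of dimension greater than $D$, then at least half of its models have more than $L$ elements.
\end{lemma}
\begin{proof}
Let $e>D$ be the largest dimension, so that there are at least $2^e$ models. Each term has at most
\[
\sum_{i\le L}\binom ei\le2^L\sum_{i=0}^e\binom ei2^{-i}=2^L(3/2)^e
\]
models with at most $L$ elements. The whole list has at most $4^L(3/2)^e$ such models. This is at most $2^e/2$, because $(4/3)^e\ge(4/3)^{52L}\ge2\cdot4^L$.
\end{proof}

\begin{theorem}\label{t:dnf}
Problem~\ref{p:dnf} can be solved deterministically with delay $O(|S|+1)$ before each solution $S$, using preprocessing time and space polynomial in $m$ and $n$. In particular, the DNF Enumeration Conjecture is false.
\end{theorem}
\begin{proof}
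While the current list has a term of dimension greater than $D$, branch on an arbitrary element. Otherwise call Algorithm~\ref{a:peel}, and regard that entire call as one leaf. This gives a binary tree of depth at most $n$ whose leaves partition the solutions.

An internal node takes $O(mn)$ time. A leaf has at most $m2^D$ solutions, so by Lemma~\ref{l:block} it takes at most $B=O(nm2^D)$ time.

Now consider a subtree whose root is internal, with $N$ solutions of total size $\sigma$. Every internal node has more than $2^D$ solutions, and nodes of the same depth have disjoint sets of solutions. The subtree therefore has $O(nN/2^D)$ nodes. By Lemma~\ref{l:block}, its running time is
\[
O\Bigl(\frac{nN}{2^D}\cdot\frac{2^D}n+LN+\sigma\Bigr)=O(LN+\sigma).
\]
Lemma~\ref{l:large} gives $\sigma\ge LN/2$, so this is $O(\sigma)$.

The recursion and the bit table use polynomial space. Lemma~\ref{l:queue}, with $a=O(1)$, completes the proof.
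\end{proof}

\subsection{Modifications for cliques and independent sets}

\begin{corollary}
Let $G$ have $n$ vertices and $\kappa$ maximal cliques. All cliques $S$ of $G$ can be listed with delay $O(|S|+1)$, using preprocessing time and space polynomial in $n$ and $\kappa$. The same holds for independent sets, with $\kappa$ the number of maximal independent sets.
\end{corollary}
\begin{proof}
List the maximal sets in time polynomial in $n$ and $\kappa$~\cite{tsukiyama}. Apply Theorem~\ref{t:dnf} with one term $(\emptyset,V\setminus K)$ for each maximal set $K$.
\end{proof}

\section{Conclusions and Future Work}

Overlapping witnesses do not force the delay to depend on the input size. Ambiguous grammars and nondeterministic automata admit delay polynomial in the size of a solution. DNF formulas, which were conjectured to rule this out, admit linear delay.

We do not know whether linear delay is attainable for all grammars, or how far the degree of the preprocessing can be reduced. Section~\ref{s:words} also relies on there being only $O(n^2)$ intervals at which a derivation can be cut. It remains open whether strong polynomial delay extends to decomposable circuits whose gates may split the variables arbitrarily.

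\begin{thebibliography}{99}
\bibitem{graphlets} A. Conte, R. Grossi, Y. Kobayashi, K. Kurita, D. Rucci, T. Uno, K. Wasa. Enumerating graphlets with amortized time complexity independent of graph size. arXiv:2405.13613, 2024.
\bibitem{survey} Y. Strozecki. Enumeration complexity. \emph{Bulletin of the EATCS} 129, 2019.
\bibitem{dnf} F. Capelli, Y. Strozecki. Enumerating models of DNF faster: Breaking the dependency on the formula size. \emph{Discrete Applied Mathematics} 303:203--215, 2021.
\bibitem{ackerman} M. Ackerman, J. Shallit. Efficient enumeration of words in regular languages. \emph{Theoretical Computer Science} 410, 2009.
\bibitem{arenas} M. Arenas, L. A. Croquevielle, R. Jayaram, C. Riveros. Efficient logspace classes for enumeration, counting, and uniform generation. PODS 2019.
\bibitem{spanners} A. Amarilli, P. Bourhis, S. Mengel, M. Niewerth. Constant-delay enumeration for nondeterministic document spanners. ICDT 2019.
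\bibitem{annotated} A. Amarilli, L. Jachiet, M. Mu\~noz, C. Riveros. Efficient enumeration for annotated grammars. PODS 2022.
\bibitem{projected} K. Bringmann, N. Fischer, Y. Wang. Efficiently listing projected trees, and equivalence of listing and enumeration. arXiv:2606.02183, 2026.
\bibitem{coppersmith} D. Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM Journal on Computing} 11(3):467--471, 1982.
\bibitem{sparse} A. Abboud, K. Bringmann, N. Fischer, M. K\"unnemann. The time complexity of fully sparse matrix multiplication. SODA 2024.
\bibitem{bova} S. Bova, F. Capelli, S. Mengel, F. Slivovsky. Knowledge compilation meets communication complexity. IJCAI 2016.
\bibitem{williams} R. Williams. Faster all-pairs shortest paths via circuit complexity. \emph{SIAM Journal on Computing} 47(5), 2018.
\bibitem{kaltofen} E. Kaltofen, Y. N. Lakshman. Improved sparse multivariate polynomial interpolation algorithms. ISSAC 1988.
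\bibitem{queue} T. Uno. Two general methods to reduce delay and change of enumeration algorithms. Technical report, National Institute of Informatics, 2003.
\bibitem{pushout} T. Uno. Constant time enumeration by amortization. WADS 2015.
\bibitem{tsukiyama} S. Tsukiyama, M. Ide, H. Ariyoshi, I. Shirakawa. A new algorithm for generating all the maximal independent sets. \emph{SIAM Journal on Computing} 6(3):505--517, 1977.
\end{thebibliography}

\end{document}
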